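# Rationality of limiting eta invariants and L²-signatures in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheeger and Gromov conjectured that two invariants of manifolds with bounded covering geometry are rational: the limit of the eta invariant under volume collapse, and the integral of the Hirzebruch $L$-form over a complete manifold of finite volume. Rong proved this in dimensions 3 and 4. We prove both conjectures in every dimension when the torsion elements of the covering group have bounded order. We also show that, up to scale, the signature is the only Pontryagin integral with this property.

## 1. Introduction

Ballmann, Brüning and Carron [BBC] write the index of a Dirac operator on a cusped manifold as a curvature integral plus corrections from the ends. For complex hyperbolic cusps they compute the corrections as limits of eta invariants and obtain rational numbers. They suggest studying such limits through the Cheeger–Gromov $\rho$-invariant. The general question behind this is an older conjecture.

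A *$\Gamma$-covering* is a principal bundle, not necessarily connected, with countable discrete group $\Gamma$. It has *bounded geometry* if $|\sec|\le1$ and its injectivity radius is at least 1.

**Conjecture** (Cheeger–Gromov [CG1, CG2]; see [Ro3, §1.d]).

1. Let $N^{4k-1}$ be closed and oriented. Let $g_i$ be metrics with $\operatorname{vol}(g_i)\to0$ whose universal coverings have bounded geometry. Then $\lim\eta(N,g_i)$ is rational.
2. Let $M^{4k}$ be complete and oriented, with finite volume and a covering of bounded geometry outside a compact set. Then $\int_ML$ is rational.

Cheeger and Gromov showed that the limit in (1) exists, and they identified the integral in (2) with an $L^2$-signature. Rong proved both statements for $k=1$ [Ro1, Ro2], by constructing injective and polarized F-structures in these dimensions. For $k\ge2$ I know only of computations in special geometries, such as fibrations [BC] and locally symmetric cusps [BBC].

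Say that $\Gamma$ has *bounded torsion* if the orders of its torsion elements are bounded. Call a $\Gamma$-covering *$\varepsilon$-thin* if every point is moved by at most $\varepsilon$ by some nontrivial element of $\Gamma$. Under bounded geometry, sufficiently small volume of the base implies $\varepsilon$-thinness. Write $\rho^{(2)}=\eta^{(2)}-\eta$ for the Cheeger–Gromov invariant.

**Theorem A.** *For all $k,m$ there is $\varepsilon>0$ with the following property. Suppose a closed oriented $N^{4k-1}$ has an $\varepsilon$-thin $\Gamma$-covering of bounded geometry, and all torsion elements of $\Gamma$ have order at most $m$. Then $\rho^{(2)}(N,\Gamma)\in\mathbb Q$. In particular, (1) holds whenever $\pi_1N$ has bounded torsion.*

**Theorem B.** *Let $M^{4k}$ be complete, connected and oriented, with $|\sec|\le1$ and finite volume. Suppose the complement of a compact set has a $\Gamma$-covering whose injectivity radius is at least 1 over the complement of a larger compact set. If $\Gamma$ has bounded torsion, then $\int_ML\in\mathbb Q$.*

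**Theorem C.** *Let $\mathcal P$ be a rational homogeneous polynomial of degree $4k$ in the Pontryagin forms that is not a multiple of $L_k$. Then every real number equals $\int_M\mathcal P$ for some complete $M^{4k}$ of finite volume whose fundamental group is torsion-free and whose universal covering has bounded geometry.*

Bounded torsion holds for virtually torsion-free groups, hyperbolic groups, CAT(0) groups and closed 3-manifold groups. For example, $\int_ML$ is rational for every complete finite-volume manifold with $-1\le\sec\le0$, even one of infinite topological type. We assume neither residual finiteness nor any isomorphism conjecture for $\Gamma$.

The torsion hypothesis is used only in Lemma 2.2(a). I do not settle the case of unbounded torsion.

The proof uses no F-structures. We cut a thin manifold into pieces with virtually abelian groups (§2). We then express an $L^2$-signature as the Chern number of a family of projections (§3), and prove that this number is rational (§4).

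### Standard facts

**(F1)** If $W^{4k}$ is compact and oriented, with a product metric near the boundary, then
$$\sigma(W)=\int_WL-\eta(\partial W),\qquad \sigma^{(2)}(W)=\int_WL-\eta^{(2)}(\partial W).$$
Here $\sigma^{(2)}$ is the von Neumann signature of the intersection form [APS, Ram, LS].

**(F2)** The invariant $\rho^{(2)}$ is independent of the metric and is unchanged by enlarging $\Gamma$. Under bounded geometry, $|\eta^{(2)}(N)|\le C(k)\operatorname{vol}N$ [CG2].

**(F3)** A complete metric with $|\sec|\le1$ is uniformly $C^1$-close to one with uniform bounds on all derivatives of curvature [CFG, Theorem 1.12]. Under bounded curvature, a lower injectivity radius bound persists, with a new constant, under a uniformly bi-Lipschitz change of metric [CGT].

**(F4)** On a complete manifold of finite volume, two metric connections with bounded curvatures and bounded difference have the same Pontryagin integrals. This is Gaffney's Stokes theorem [Ga] applied to the transgression form.

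**(F5)** The local lemma [EL]: suppose each of finitely many events has probability at most $1/(4b)$ and is independent of the collection of all but $b$ of the others. Then with positive probability none occurs.

## 2. Cutting a thin manifold

A *cutting* of a compact manifold $X$ is a smooth map $\phi:X\to\mathbb R^d$ such that 0 is a regular value of every subfamily $(\phi_j)_{j\in J}$ and of its restriction to $\partial X$.

Put $I_-=(-\infty,0]$, $I_0=\{0\}$ and $I_+=[0,\infty)$. For $s\in S=\{-,0,+\}^d$, let
$$O_s=\prod_jI_{s_j},\qquad X_s=\phi^{-1}(O_s).$$
Order $S$ by inclusion of the $O_s$. The *faces* $X_s$ are compact manifolds with corners.

Given a $\Gamma$-covering, each component $F$ of a lifted face $\widetilde X_s$ has a finitely generated stabilizer $G_F$. Call the cutting *acyclic* if every $G_F$ is virtually abelian and contains an element of infinite order that acts trivially on $H_*(F;\mathbb C)$.

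The topological core of the paper is the following result, valid for every $\Gamma$.

**Theorem D.** *Let $W^{4k}$ be compact and oriented, with a $\Gamma$-covering. If $\partial W$ has an acyclic cutting, then $\sigma^{(2)}(W)\in\mathbb Q$.*

In this section we produce acyclic cuttings. The use of a uniform Sard theorem follows [CG3].

**Lemma 2.1.** *Let $\mathcal F$ be a $C^\infty$-bounded family of maps from a closed Euclidean ball to $\mathbb R^q$. Let $T_c(f)$ be the set of $t\in\mathbb R^q$ for which some $x$ satisfies*
$$|f(x)-t|\le c,\qquad \min_{|v|=1}|df_x^*v|\le c.$$
*Then the measure of $T_c(f)$ tends to 0 as $c\to0$, uniformly for $f\in\mathcal F$.*

*Proof.* Given $f_i\in\mathcal F$ and $c_i\to0$, pass to a subsequence converging smoothly to $f$. The sets $T_{c_i}(f_i)$ eventually lie in any given neighbourhood of the critical values of $f$. These form a compact null set. ∎

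**Lemma 2.2.** *Let $\widetilde N\to N^n$ be an $\varepsilon$-thin covering of bounded geometry of a closed manifold, with torsion orders at most $m$. Put $\ell(x)=\min_{\gamma\ne1}d(x,\gamma x)$, and let $\gamma_x$ attain the minimum. Given $\mu,a>0$, the following hold if $\varepsilon\le\varepsilon(n,m,\mu,a)$.*

(a) *$\gamma_x$ has infinite order.*

(b) *Some positive power $\gamma$ of $\gamma_x$ satisfies*
$$d(y,\gamma y)\le J(n,\mu)\,\ell(x)+\mu\,d(x,y)\qquad\text{whenever }d(x,y)\le\tfrac12 .$$

(c) *The elements moving $x$ by at most $a\ell(x)$ generate a group with a normal abelian subgroup of index at most $w=w(n)$.*

*Proof.* (a) Otherwise the orbit of $x$ under $\gamma_x$ has diameter at most $m\varepsilon$. Its centre of mass is then a fixed point, which is impossible.

(b) Move a frame at $x$ by $\gamma_x^j$ for $0\le j\le J_0$, and parallel transport the images back to $x$. Given $\mu'>0$, two of these frames are $\mu'$-close if $J_0=J_0(n,\mu')$ is large. Holonomy around the small triangles involved is $O((J_0\varepsilon)^2)$. So some $\gamma=\gamma_x^j$ with $1\le j\le J_0$ has differential within $2\mu'$ of parallel transport from $x$ to $\gamma x$. Since $\gamma\exp_xv=\exp_{\gamma x}(d\gamma\,v)$, the Jacobi field estimate gives
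$$d(y,\gamma y)\le C(n)\bigl(J_0\ell(x)+\mu'd(x,y)\bigr).$$

(c) Take counterexamples with $\varepsilon_i\to0$ and rescale so that $\ell(x_i)=1$. The pointed coverings converge to $\mathbb R^n$. The number of generators is bounded by packing, so along a subsequence they converge to Euclidean isometries generating a group $G$.

A fixed word in the generators is either trivial or moves $x_i$ by at least 1. Hence $G$ is discrete, and each relation of $G$ holds for large $i$. By Bieberbach's theorem [Rat, §5.4], $G$ is finitely presented and has a normal abelian subgroup of index at most $w(n)$. For large $i$ our group is therefore a quotient of $G$, a contradiction. ∎

**Proposition 2.3.** *In the setting of Lemma 2.2, if $\varepsilon\le\varepsilon(n,m)$, then $N$ has an acyclic cutting.*

*Proof.* We may assume that $N$ is connected. By (F3) and rescaling, we may assume that all derivatives of curvature are bounded in terms of $n$.

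*Step 1: cutting at a given scale.* Let $r:N\to(0,1/100]$ be any $1/100$-Lipschitz function. The constants in this step depend only on $n$.

Choose a maximal disjoint family of balls $B(p_j,r_j/3)$, where $r_j=r(p_j)$. The balls $B(p_j,r_j)$ cover $N$. By Bishop–Gromov, each $B(p_j,4r_j)$ meets boundedly many of the other such balls, and these have comparable radii.

Mollifying on $\widetilde N$ with a radial kernel gives smooth functions $f_j$ on $N$ with
$$|f_j-d(p_j,\cdot)/r_j|\le1/10,\qquad |\nabla^if_j|\le C_ir_j^{-i}\quad(i\ge1).$$
Put $\phi_j=f_j-t_j$, with the $t_j$ independent and uniform in $[2,3]$. Then $\phi_j<0$ on $B(p_j,r_j)$, and $\{\phi_j\le1/2\}\subset B(p_j,4r_j)$.

For $c<1/4$ and an index set $J$, consider the event that at some point we have $|\phi_j|\le2c$ for all $j\in J$ and the $d\phi_j$, $j\in J$, are dependent. It is possible only if the corresponding balls meet. Its probability is uniformly small for small $c$, by Lemma 2.1 in a rescaled exponential chart. Each possible event shares variables with boundedly many others. By (F5) we can fix $c=c(n)$ and the $t_j$ so that

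> at every point, the $d\phi_j$ with $|\phi_j|\le2c$ are linearly independent.

In particular, $\phi$ is a cutting.

A partition of unity now gives vector fields $Y_j$ with $d\phi_i(Y_j)=\delta_{ij}$ on $\{|\phi_i|\le c\}$. For $i\ne j$, the flow of $Y_j$ preserves each level set $\{\phi_i=t\}$ with $|t|\le c$. Flowing successively along the $Y_j$ therefore deformation retracts
$$N_s^c=\{x:\operatorname{dist}(\phi_j(x),I_{s_j})\le c\text{ for all }j\}$$
onto $N_s$.

Every nonempty face has $s_j=-$ for some $j$. The gradient bounds give $\delta=\delta(n)>0$ such that, for this $j$, paths of length at most $\delta r_j$ starting in $N_s$ stay in $N_s^c$.

*Step 2: choice of scale.* Choose $\mu$, and then $a\ge1$, so that
$$w!\,\bigl(J(n,\mu)/a+(8w+4)\mu\bigr)\le\delta. \tag{2.1}$$
Define
$$r(x)=\max_y\bigl(a\ell(y)-d(x,y)/100\bigr).$$
This function is invariant and $1/100$-Lipschitz, and $a\ell\le r\le a\varepsilon$. The maximum is attained within distance $100a\varepsilon$ of $x$. Lemma 2.2(b) with parameter $1/(100a)$ therefore gives $r\le a'\ell$, where $a'=a'(n)$.

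*Step 3: acyclicity.* Let $F$ be a component of $\widetilde N_s$, with $s_j=-$. For a suitable lift $p$ of $p_j$, it lies in $G\cdot B(p,4r_j)$, where $G$ is generated by the elements moving $p$ by less than $8r_j$. Moreover $G_F\subset G$. By Lemma 2.2(c), $G$ has a normal abelian subgroup $G_0$ of index at most $w$.

Take $\gamma$ from Lemma 2.2(b) at $p$, and put $\lambda=\gamma^{w!}\in G_0$. It has infinite order. The cosets of $G_0$ have representatives of word length at most $w$, so
$$G\cdot B(p,4r_j)\subset G_0\cdot B(p,(8w+4)r_j).$$
The displacement function of $\lambda$ is $G_0$-invariant. By (2.1), it is at most $\delta r_j$ on this set.

Join each $x\in F$ to $\lambda x$ by the short geodesic and apply the lifted retraction from Step 1. This shows that $\lambda$ preserves $F$ and is homotopic to the identity on $F$. ∎

## 3. From the signature to a Chern number

Write $\mathcal NG$ for the group von Neumann algebra and $\mathcal UG$ for its algebra of affiliated operators.

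### 3.1. Three rings

Let $\Lambda$ be free abelian of finite rank, and write its characters as $\chi=e^{2\pi i\theta}\in\widehat\Lambda$. Then $\mathcal U\Lambda$ is the algebra of measurable functions on the torus $\widehat\Lambda$, which carries its Haar probability measure.

A *rational subdivision* of $\widehat\Lambda$ is given by finitely many walls $\{\chi(\lambda)=1\}$, where the elements $\lambda\ne1$ include a basis. Every rational affine hyperplane in $\theta$-space maps into some wall. We regard each closed chamber as a compact convex rational polytope $P$ in $\theta$-space. Define:

- $R(P)$: continuous complex functions on the open chamber that are semialgebraic in the real and imaginary parts of the $\chi(\lambda)$;
- $A(P)$: continuous complex functions on $P$;
- $B(P)=R(P)\cap A(P)$.

Note that $e^{2\pi if}\in B(P)$ for every rational affine function $f$ of $\theta$.

Let $G$ be finitely generated and virtually abelian, with a normal free abelian subgroup $\Lambda$ of finite index. For $Z\in\{R,B,A\}$, each $G$-invariant rational subdivision gives a $*$-algebra
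$$\bigoplus_{g\in\Lambda\backslash G}\Bigl(\prod_PZ(P)\Bigr)g\ \subset\ \mathcal UG.$$
We call it a *stage*, and let $Z(G)$ be the union of the stages. The stages of $A(G)$ are separable C\*-algebras.

The ring $Z(G)$ does not depend on $\Lambda$. Indeed, for $\Lambda'\subset\Lambda$ of finite index, the coefficients in $f=\sum f_\lambda\lambda$ are obtained by averaging $f\lambda^{-1}$ over the fibres of $\widehat\Lambda\to\widehat{\Lambda'}$.

For a subgroup $H\subset G$, take preimages and images of chambers under the surjection $\widehat\Lambda\to\widehat{\Lambda\cap H}$. This gives:

**(3.1)** Each stage of $Z(H)$ lies in a stage of $Z(G)$. The intersection of a stage of $A(G)$ with $\mathcal NH$ lies in a stage of $A(H)$.

**Lemma 3.1.** *For a component $F$ of a lifted face of an acyclic cutting, the complex $R(G_F)\otimes_{\mathbb CG_F}C_*(F)$ is contractible. A manifold with an acyclic cutting has zero $L^2$-Betti numbers.*

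*Proof.* Some $\lambda\ne1$ in $\Lambda\subset G_F$ acts trivially on $H_*(F;\mathbb C)$. The finite free $\mathbb C\Lambda$-complex $C_*(F)$ therefore becomes acyclic, hence contractible, after inverting $1-\lambda$. This element is invertible in $R(\Lambda)$, and
$$R(G_F)\otimes_{\mathbb CG_F}C_*(F)=R(\Lambda)\otimes_{\mathbb C\Lambda}C_*(F).$$
This proves the first claim. The second follows by extending scalars to $\mathcal U\Gamma$ and applying Mayer–Vietoris. ∎

Let $\mathbf L$ denote the 4-periodic projective algebraic $L$-theory spectrum. Our rings contain $1/2$ and $i$, so symmetric and quadratic $L$-groups agree and are 2-periodic. The next lemma is in the spirit of [Br].

**Lemma 3.2.** *The inclusions $R(G)\supset B(G)\subset A(G)$ induce isomorphisms on $L_*\otimes\mathbb Q$.*

*Proof.* It suffices to treat a cofinal family of stages. Let $C$ be the centralizer of $\Lambda$ in $G$. Choose an invariant rational inner product and a torsion point of $\widehat\Lambda$ with stabilizer $C$. Use subdivisions that refine the Voronoi decomposition of its orbit. Then every chamber has stabilizer $C$.

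The inclusion $\Lambda\subset\Lambda\otimes\mathbb Q$ extends, by the transfer, to a homomorphism $\beta:C\to\Lambda\otimes\mathbb Q$. Over a chamber, the elements $e^{-2\pi i\theta(\beta g)}g$ form a copy of $C/\Lambda$. So the stage is
$$\prod_{P\bmod G}Z(P)\otimes M_{[G:C]}(\mathbb C[C/\Lambda]).$$
Free and projective $L$-groups agree rationally. By Morita invariance, it remains to show that $\mathbb C\to Z(P)$ is an isomorphism on free $L$-groups. Evaluation at a point shows injectivity.

*Claim.* Let $u$ be a unitary matrix over $Z(P)$. There is a finite sequence $u=u_0,\dots,u_b$ of such matrices, with $u_b$ constant and $\sup\|u_i-u_{i+1}\|<1$. If $u$ is self-adjoint, all $u_i$ can be taken self-adjoint.

For $A(P)$ and $B(P)$, contract $P$ linearly to a rational interior point and sample at rational times.

For $R(P)$, triangulate the compact semialgebraic closure of the graph of $u$ so that the graph is the complement of a full subcomplex. This complement deforms linearly, at bounded speed, onto the subcomplex spanned by the remaining vertices. Since $u$ is uniformly continuous on the closure, sampling the deformation changes $u$ by small steps. It ends in a compact subset of the open chamber, which we contract as before. This proves the claim.

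A nonsingular Hermitian matrix $h$ is congruent to the self-adjoint unitary $h|h|^{-1}$. Two self-adjoint unitaries $u,u'$ at distance less than 1 are conjugate by the unitary part of $1+u'u$. So $h$ is congruent to a constant matrix. This handles $L_0$.

An element of $L_1$ is represented by two lagrangians in the form $1\oplus(-1)$, and these are graphs of unitary matrices. The class of a pair of lagrangians is additive under concatenation, and it vanishes if they have a common lagrangian complement. If $\|u-u'\|<1$, the graph of $-u$ is a complement to the graphs of both $u$ and $u'$. By the claim every class comes from $L_1(\mathbb C)=0$. ∎

### 3.2. A family of projections

Let $\mathcal X$ be a free $\Gamma$-set with finitely many orbits. Let $\mathcal M(\mathcal X)$ be the algebra of bounded equivariant operators on $\ell^2(\mathcal X)$. It is a matrix algebra over $\mathcal N\Gamma$, with trace
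$$\tau(a)=\sum_{x\bmod\Gamma}a_{xx}.$$

Call an invariant partition $\Pi$ of $\mathcal X$ *admissible* if each block $F$ has a finitely generated virtually abelian stabilizer $G_F$. It defines algebras of block-diagonal operators
$$Z(\Pi)=\prod_{F\bmod\Gamma}M_{|G_F\backslash F|}(Z(G_F)),$$
with the evident stages. By (3.1), these algebras increase when $\Pi$ is made coarser.

For a smooth family $p$ of projections in $\mathcal M(\mathcal X)$, put
$$\operatorname{ch}_\tau(p)=\sum_j\frac1{j!}\Bigl(\frac i{2\pi}\Bigr)^j\tau\bigl(p\,(dp)^{2j}\bigr).$$
This is a closed form.

**Proposition 3.3.** *Under the hypotheses of Theorem D, $\sigma^{(2)}(W)$ is a rational multiple of $\int_Y\operatorname{ch}_\tau(p)$, where:*

- *$Y$ is a triangulated sphere, and $p:Y\to\mathcal M(\mathcal X)$ is a smooth family of projections;*
- *each simplex $\Delta$ has an admissible partition $\Pi_\Delta$, and the partitions of its faces refine $\Pi_\Delta$;*
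- *$p|_\Delta$ takes values in a stage of $A(\Pi_\Delta)$.*

We use two results from $L$-theory.

**(L1)** Let $(R_s)_{s\in S}$ be a diagram of rings with involution, and let $z(s)$ be the number of zeros in $s$. An $n$-dimensional *Poincaré ad* over the diagram assigns to each $s$ an $(n-z(s))$-dimensional algebraic Poincaré pair over $R_s$, whose boundary is the union of the pieces induced from $t<s$. It defines a class in $\pi_n\operatorname{hocolim}_S\mathbf L(R_s)$. Under compatible maps $R_s\to R$, this class goes to the class of the glued complex in $L_n(R)$. This is the cycle description built into the definition of $L$-spectra [Ra, §§12–13; LM]. For $d=1$, an ad is two Poincaré pairs over $R_\pm$ with a common boundary over $R_0$.

**(L2)** On separable complex C\*-algebras there is a natural equivalence of spectra $\mathbf K[1/2]\simeq\mathbf L[1/2]$. On $\pi_0$ it sends a projection to its positive definite form [LN, Theorems A and C].

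*Proof of Proposition 3.3.* *Step 1: extend the cutting.* Extend the functions $\phi_j$ to $W$, as products near a collar $\partial W\times[0,2]$ and generically elsewhere. Add a function whose nonpositive set is this collar. Add finitely many further functions whose nonpositive sets are balls, disjoint from $\partial W$, with interiors covering the closure of the rest of $W$. Small generic changes of their levels give a cutting.

Every nonempty face lies in a ball or in the collar over a face of $\partial W$. So all its stabilizers are virtually abelian.

*Step 2: a class in $L$-theory.* Triangulate $W$ compatibly with the faces, and let $\mathcal X$ be the vertex set of $\widetilde W$. The blocks of $\Pi_s$ are the vertex sets of the components of $\widetilde W_s$, together with singletons for all other vertices.

Base each simplex at its first vertex. Then the chain complex of $\widetilde W_s$ and its symmetric structure are defined over $R(\Pi_s)$, because each simplex has its vertices in a single block. By Lemma 3.1, the part of this complex lying over $\partial W$ is contractible. Dividing out these parts gives a Poincaré ad, and hence a class
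$$[W]\in\pi_{4k}\operatorname{hocolim}_S\mathbf L(R(\Pi_s)).$$

Over the affiliated operators, the glued complex is Morita equivalent to $C_*(W;\mathcal U\Gamma)$. Since $\mathcal U\Gamma$ is von Neumann regular, this complex is equivalent to its homology. Its von Neumann signature is therefore $\sigma^{(2)}(W)$.

*Step 3: pass to $K$-theory.* By Lemma 3.2 we may rationally replace $R$ by $B$, and then by $A$, without changing the image over the affiliated operators. Since $L$-theory commutes with directed unions, the class comes from a nested system of stages $A_s\subset A(\Pi_s)$. Let $A_\infty\subset\mathcal M(\mathcal X)$ be the C\*-algebra they generate. By periodicity and (L2), we obtain a class
$$v\in\pi_0\operatorname{hocolim}_S\mathbf K(A_s)\otimes\mathbb Q$$
whose image in $K_0(A_\infty)\otimes\mathbb Q$ has trace $\sigma^{(2)}(W)$.

Make $d$ even by adding a positive constant function if necessary, and put
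$$D=\{f\in C_0(\mathbb R^d,A_\infty):f(O_s)\subset A_s\text{ for all }s\}.$$
In one variable, evaluation at 0 identifies $\mathbf K(D)$ with the fibre of $\mathbf K(A_0)\to\mathbf K(A_-)\oplus\mathbf K(A_+)$. This fibre is the loop spectrum of the homotopy pushout. Iterating gives a natural equivalence
$$\mathbf K(D)\simeq\Omega^d\operatorname{hocolim}_S\mathbf K(A_s).$$
For the constant diagram $A_\infty$ this is the suspension isomorphism, up to sign.

Thus an integer multiple of $v$ is represented by $[p]-[1_q]\in K_0(D)$. Its image in $K_0(C_0(\mathbb R^d,A_\infty))$ is, up to sign, the Bott class times the image of that multiple of $v$. The Bott class has Chern number $\pm1$. So $\int\operatorname{ch}_\tau(p)$ equals $\sigma^{(2)}(W)$ times a nonzero integer.

Smooth compactly supported elements are dense in $D$ and are stable under holomorphic functional calculus. We may therefore take $p$ smooth, and equal to a constant scalar matrix outside an open cube. Absorb the matrix size by replacing $\mathcal X$ with finitely many copies of itself.

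Triangulate $Y=\mathbb R^d\cup\{\infty\}$ compatibly with the cube and the orthants. If $\Delta$ meets the open cube, let $\Pi_\Delta=\Pi_s$ for the least $s$ with $\Delta\subset O_s$. Otherwise let each block consist of the copies of one vertex. ∎

## 4. Rationality of the Chern number

We first reduce to free abelian groups by Artin induction. We then combine a splitting principle with Sullivan's rational polynomial forms [Su].

### 4.1. A chain complex of projections

Let $p:\Delta^j\to\mathcal M(\mathcal X)$ be a family of projections. Join $x,x'\in\mathcal X$ when the entry $p_{xx'}$ is not identically zero. The components of this graph form the *support partition* $\Pi_p$.

Call $(\mathcal X,p)$ a *$j$-cell* if $\Pi_p$ is admissible and $p$ is a smooth map into a stage of $A(\Pi_p)$. By (3.1), it suffices to check this for some coarser admissible partition. In particular, faces of cells are cells. A cell is *abelian* if the stabilizers of its blocks are free abelian.

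For a $\Gamma$-set $\mathcal B$, a cell *over $\mathcal B$* has in addition an equivariant map $\mathcal X\to\mathcal B$ that is constant on blocks. Let $C_j(\mathcal B)$ be the rational vector space generated by isomorphism classes of $j$-cells over $\mathcal B$, subject to two relations:

- A disjoint union of cells equals their sum.
- Two cells $p$ and $upu^*$ are equal if $u$ is a constant diagonal matrix of roots of unity. The matrix $u$ need not be equivariant.

A basis consists of the equivalence classes of cells with a single orbit of blocks. The alternating sum of faces makes $C_*(\mathcal B)$ a chain complex, functorial in $\mathcal B$. The abelian cells span a subcomplex $C_*^{\rm ab}(\mathcal B)$.

Conjugation by a diagonal unitary does not change diagonal entries. So
$$\mathbf c(p)=\int_{\Delta^j}\operatorname{ch}_\tau(p)$$
respects both relations. By Stokes' theorem it is a cocycle.

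**Lemma 4.1.** *If the stabilizers of $\mathcal B$ are finitely generated and virtually abelian, then $Q_*=C_*(\mathcal B)/C^{\rm ab}_*(\mathcal B)$ is acyclic.*

*Proof.* We may assume $\mathcal B=\Gamma/G$. Taking the fibre over the base point, we work with free $G$-sets. Choose a normal free abelian subgroup $\Lambda$ of finite index, and put $\Phi=G/\Lambda$.

Given a representation $\pi:\Phi\to U(q)$ and an equivariant map $l:\mathcal X\to\Phi$, let $U=\operatorname{diag}(\pi(l(x)))$. The family
$$U^*(p\otimes1)U,\qquad\text{with entries }\ p_{xx'}\,\pi\bigl(l(x)^{-1}l(x')\bigr),$$
is a cell on $\mathcal X\times\{1,\dots,q\}$, where $G$ acts on the first factor. It is abelian if $p$ is.

Let $T_\pi(p)$ be the average of these cells over the finitely many maps $l$. This respects the relations and commutes with faces, so it is a chain map on $Q_*$. It has the following properties.

1. $T_1=\mathrm{id}$ and $T_{\pi\oplus\pi'}=T_\pi+T_{\pi'}$.
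2. Equivalent representations give chain homotopic maps. Join them by a smooth path of conjugates and use the standard triangulation of $\Delta^j\times[0,1]$.
3. $T_{\rm reg}=0$ for the regular permutation representation, because the resulting stabilizers lie in $\Lambda$.
4. For a character $\xi$ of a cyclic subgroup $C\subset\Phi$, we have $T_{\operatorname{Ind}_C^\Phi\xi}=T_{\operatorname{Ind}_C^\Phi1}$ in the standard monomial bases. Indeed, the two matrices $U$ differ by a diagonal matrix of roots of unity.

Since $\bigoplus_\xi\operatorname{Ind}_C^\Phi\xi$ is the regular representation, $T_{\operatorname{Ind}_C^\Phi1}$ vanishes on $H_*(Q)$. By Artin's induction theorem, the trivial representation is a rational combination of the $\operatorname{Ind}_C^\Phi1$ with $C$ cyclic. So the identity of $H_*(Q)$ is zero. ∎

### 4.2. Rational splittings

Let $P$ be a rational polytope with coordinates $\theta$, and let $y$ be barycentric coordinates on $\Delta^j$. Let $E$ be a Hermitian bundle of rank $q$ over $\Delta^j\times P$. All data are smooth in $y$, with $y$-derivatives jointly continuous in $(y,\theta)$. Forms and connections are taken in the $y$-directions only.

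A *rational splitting* of $E$ is an orthonormal frame $e_1,\dots,e_q$ together with 1-forms $\alpha_1,\dots,\alpha_q$ with coefficients in $\mathbb Q[y,\theta]$. We take these data modulo permutations and the changes
$$(e_a,\alpha_a)\mapsto(e^{2\pi if}e_a,\ \alpha_a+df),\qquad f\in\mathbb Q[y,\theta]. \tag{4.1}$$
A splitting defines a connection by $\nabla e_a=2\pi i\,\alpha_ae_a$. Its Chern character form is $\sum_a\exp(-d\alpha_a)$, which has coefficients in $\mathbb Q[y,\theta]$.

A *mixed splitting* is a finite formal rational combination of splittings whose coefficients sum to 1. The coefficients may be negative. Direct sums of mixed splittings are defined by multilinear extension.

**Lemma 4.2.** *Mixed splittings on the proper faces of $\Delta^j$ that agree on intersections extend to a mixed splitting on $\Delta^j$.*

*Proof.* Trivialize $E$. As $j$ varies, the splittings of the trivial bundle form a simplicial set
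$$\mathcal S=\bigl(\mathcal F\times(\Omega^1)^q\bigr)\big/\bigl((\Omega^0/\mathbb Z)^q\rtimes S_q\bigr).$$
Here $\mathcal F\simeq U(q)$ is the simplicial set of frames, and $\Omega^i$ consists of the $i$-forms with coefficients in $\mathbb Q[y,\theta]$. The action is free.

The simplicial vector spaces $\Omega^i$ are contractible [Su], so exponentiation identifies $\Omega^0/\mathbb Z$ with $U(1)$ up to weak equivalence. Evaluation at a point of $P$ therefore gives $\mathcal S\simeq U(q)/N(T)$, where $N(T)$ is the normalizer of the diagonal torus.

This space has the rational homology of a point, because $H^*(U(q)/T;\mathbb Q)$ is the regular representation of $S_q$. So the kernel of the augmentation $\mathbb Q[\mathcal S]\to\mathbb Q$ is a contractible simplicial vector space, and in particular a Kan complex. The mixed splittings form a translate of this kernel. ∎

**Lemma 4.3.** *The cocycle $\mathbf c$ is rational on the cycles of $C_*^{\rm ab}(\mathrm{pt})$.*

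*Proof.* Consider a single block $(H,F,p)$ of an abelian cell. Thus $H$ is free abelian, it acts freely on $F$ with finitely many orbits, and the support graph on $F$ is connected. The Fourier transform decomposes $\ell^2(F)$ into the finite-dimensional spaces
$$V_F(\chi)=\{v:F\to\mathbb C\ :\ v(hx)=\chi(h)v(x)\},\qquad\chi\in\widehat H.$$
For each chamber $P$ of a sufficiently fine subdivision, the image of $p$ is a bundle $E_F$ over $\Delta^j\times P$, with connection $p\,d$. A mixed splitting of the block means one on each chamber. We identify such data under refinement of the subdivision.

*Faces.* On a face of $\Delta^j$, the set $F$ breaks into smaller blocks $F'$ with stabilizers $H'$, and
$$E_F(\chi)=\bigoplus_{F'\bmod H}E_{F'}(\chi|_{H'}). \tag{4.2}$$
These decompositions respect the connections and are transitive under passage to smaller faces. Changing a representative $F'$ changes the identification by a scalar $\chi(h)$. By (4.1) this has no effect on splittings.

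*Symmetries.* An isomorphism of blocks consists of a group isomorphism, a compatible bijection of the sets, and a diagonal matrix $u$ of roots of unity, which together carry one projection to the other. Connectedness of the support implies $u(hx)=\xi(h)u(x)$ for a character $\xi$ of finite order. So isomorphisms act on the tori by rational affine maps, and they preserve the notion of a rational splitting. The subgroup of automorphisms given by $H$ and by scalar matrices $u$ acts trivially on splittings.

This subgroup has finite index. To see this, keep only the edges with $\max_y|p_{xx'}(y)|\ge\delta$. For small $\delta>0$ the resulting graph is connected, since $H$ is finitely generated and $H\backslash F$ is finite. It is locally finite, since the columns of $p$ form compact families in $\ell^2$. Automorphisms preserve this graph. The underlying bijection of an automorphism is determined by its restriction to a fixed large ball, and modulo $H$ there are finitely many such restrictions. Finally, the bijection determines $u$ up to a scalar.

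*Choice of splittings.* By induction on $j$, we choose mixed splittings of all blocks that are invariant under isomorphisms and compatible with faces through (4.2).

Take one representative of each isomorphism class. The earlier choices prescribe compatible mixed splittings on its proper faces. Pass to a common rational subdivision and extend them over each chamber by Lemma 4.2. Then average over the finite group through which the automorphisms act. The boundary values were already invariant, so averaging does not change them. Transport the result to all isomorphic blocks.

*Conclusion.* For a splitting with connection $\nabla$, the linear path from $\nabla$ to $p\,d$ gives a Chern–Simons form with
$$\operatorname{ch}(p\,d)-\operatorname{ch}(\nabla)=d\operatorname{cs}(\nabla,p\,d).$$
Extend $\operatorname{ch}(\nabla)$ and $\operatorname{cs}$ linearly to the chosen mixed splittings. Integrate them over $\widehat H$ and sum over the blocks modulo $\Gamma$. For every abelian cell this gives forms $\omega(p)$ and $\kappa(p)$ on $\Delta^j$ with
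$$\operatorname{ch}_\tau(p)=\omega(p)+d\kappa(p).$$

Both forms respect the defining relations. They also commute with restriction to faces. This follows from (4.2), from additivity under direct sums, and from the fact that $\widehat H\to\widehat{H'}$ preserves Haar measure.

The integral of a rational polynomial over a rational polytope is rational. Hence $\omega(p)$ has coefficients in $\mathbb Q[y]$, and $\int_{\Delta^j}\omega(p)\in\mathbb Q$. On a cycle, the terms $\int_{\partial\Delta^j}\kappa(p)$ cancel. ∎

### 4.3. Proof of Theorem D

Take $Y$, $p$ and $\Pi_\Delta$ from Proposition 3.3, and order the vertices of $Y$. Regard $\Pi_\Delta$ as the $\Gamma$-set of its blocks. Then $z_\Delta=p|_\Delta$ is a cell over $\Pi_\Delta$.

By induction on dimension, choose $h_\Delta\in C_{\dim\Delta+1}(\Pi_\Delta)$ with
$$z_\Delta-h_{\partial\Delta}-\partial h_\Delta\in C^{\rm ab}_*(\Pi_\Delta).$$
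Here $h_{\partial\Delta}$ is the alternating sum of the images of the chains chosen for the faces. The choice is possible by Lemma 4.1, because $z_\Delta-h_{\partial\Delta}$ is a cycle modulo abelian cells.

Map to $C_*(\mathrm{pt})$ and sum over the fundamental cycle of $Y$. The terms $h_{\partial\Delta}$ cancel, so $\sum\pm z_\Delta$ is homologous to an abelian cycle. Lemma 4.3 gives $\int_Y\operatorname{ch}_\tau(p)\in\mathbb Q$, and hence $\sigma^{(2)}(W)\in\mathbb Q$. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** By Proposition 2.3, $N$ has an acyclic cutting. As in [CW], embed $\Gamma$ in a countable acyclic group $\Gamma'$ [BDH]. The bordism group $\Omega_{4k-1}(B\Gamma')=\Omega_{4k-1}$ is finite. So for some $b>0$, the disjoint union of $b$ copies of $N$ bounds a manifold $W$ over $\Gamma'$.

The cutting remains acyclic for the induced covering. By (F1), (F2) and Theorem D,
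$$b\,\rho^{(2)}(N,\Gamma)=\sigma(W)-\sigma^{(2)}(W)\in\mathbb Q.$$

In the situation of Conjecture (1), the universal covering is $\varepsilon$-thin for large $i$. By (F2), $\eta(N,g_i)\to-\rho^{(2)}(N,\pi_1N)$, which is rational. ∎

**Proof of Theorem B.** By (F3) and (F4), we may assume that all derivatives of curvature are bounded. We need a good chopping as in [CG3], with uniform collars, and we include the construction.

Let $f$ be a smooth function within bounded distance of $d(x_0,\cdot)$, with all derivatives bounded. Far out in $M$, choose a cover of bounded multiplicity by balls $B_\alpha$ of a fixed small radius. Choose bump functions $\psi_\alpha$ equal to 1 on $B_\alpha$, with uniformly bounded derivatives and bounded overlap. All these functions are obtained by mollifying on the covering.

For large $T$, put $f_T=f+\sum t_\alpha\psi_\alpha$, with the $t_\alpha$ independent and uniform in $[0,1]$. Consider the event that $|f_T-T|+|df_T|\le c$ somewhere on $B_\alpha$. Only finitely many of these events are possible. Conditioning on the other variables and applying Lemma 2.1 shows that each has uniformly small probability for small $c$. By (F5) we can arrange
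$$|f_T-T|+|df_T|>c$$
everywhere, with $c>0$ independent of $T$.

Take widely spaced $T_0<T_1<\cdots$, and put
$$M_i=\{f_{T_i}\le T_i\},\qquad\Sigma_i=\partial M_i,\qquad W_i=\overline{M_i\setminus M_0}.$$
The $\Sigma_i$ have disjoint collars of uniform width and with uniformly bounded local geometry on the covering. In particular, $\operatorname{vol}\Sigma_i\to0$. Make the metric a product on smaller collars of uniform width, keeping uniform bounds. By (F4) this does not change $\int_ML$.

After a fixed rescaling, the coverings of all the $\Sigma_i$ and of the doubles of all the $W_i$ have bounded geometry. If $T_0$ is large, all these closed manifolds have small volume. Theorem A then gives $\rho^{(2)}(\Sigma_0,\Gamma)\in\mathbb Q$.

By Proposition 2.3 and Lemma 3.1, the double of $W_i$ has zero $L^2$-Betti numbers. So does its retract $W_i$, and hence $\sigma^{(2)}(W_i)=0$.

Apply the first formula of (F1) to $M_0$ and the second to $W_i$. Adding them gives
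$$\int_{M_i}L=\sigma(M_0)+\eta(\Sigma_0)-\eta^{(2)}(\Sigma_0)+\eta^{(2)}(\Sigma_i).$$
The last term tends to zero by (F2). Therefore
$$\int_ML=\sigma(M_0)-\rho^{(2)}(\Sigma_0,\Gamma)\in\mathbb Q.\qquad∎$$

## 6. Proof of Theorem C

We use projective bundles as bordism generators, as in [Ko]. For $j\ge2$, let
$$X_j=\mathbb P(E\oplus E^{-1}\oplus\mathbb C^{2j-3})\longrightarrow T^4,$$
where $E$ is a line bundle whose Chern class $x$ satisfies $x^2\ne0$.

The stable Chern roots of $X_j$ are $y+x$, $y-x$ and $2j-3$ copies of $y$, with $y^{2j-3}(y^2-x^2)=0$. The sum of their $2j$-th powers therefore integrates to
$$(2j-1)(2j+1)\int_{T^4}x^2\ne0.$$
By Thom's criterion, $\mathbb{CP}^2,X_2,X_3,\dots$ generate $\Omega_*\otimes\mathbb Q$ as a polynomial ring. Each $X_j$ has signature zero, since the signature is multiplicative in bundles with connected structure group. As $\mathcal P$ is not a multiple of $L_k$, it is nonzero on some $X_j\times Z$, where $Z$ is a product of generators or a point.

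Replace the base $T^4$ of this factor $X_j$ by $\Sigma\times T^2$. Here $\Sigma$ is a noncompact oriented hyperbolic surface of finite area, and $T^2$ is flat of area 1. The area form $\omega_\Sigma$ is exact. So for every real $t$ there is a Hermitian line bundle with a connection whose Chern form is
$$x_t=t\,\omega_\Sigma+\omega_{T^2}.$$
Give the associated projective bundle its connection metric, and let $M_t$ be its product with $Z$.

The manifold $M_t$ is complete, has finite volume, and has torsion-free fundamental group. The form $x_t$ lifts to an invariant form on $\mathbb H^2\times\mathbb R^2$, so the universal covering of $M_t$ has a cocompact isometry group. After rescaling, it has bounded geometry.

By (F4), we may compute $\int_{M_t}\mathcal P$ with the direct sum of the base and vertical connections. The Pontryagin forms of $\Sigma\times T^2$ vanish. Integration over the fibre gives $a\,x_t^2$, where $a$ depends only on $\mathcal P$ and on the circle action on the fibre $\mathbb{CP}^{2j-2}\times Z$. The closed case shows that $a\ne0$. Thus
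$$\int_{M_t}\mathcal P=2a\,t\operatorname{area}(\Sigma),$$
which takes every real value. ∎
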